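\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Osc}{Osc}

\title{Exponential Ergodicity of Reflecting Brownian Motion in Every Dimension:
A Converse to the Dupuis--Williams Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A semimartingale reflecting Brownian motion (SRBM) in the $d$-dimensional orthant is specified by a drift $\theta$, a nonsingular covariance matrix $\Sigma$ and a reflection matrix $R$. Dupuis and Williams showed that it is positive recurrent when all fluid paths of $(\theta,R)$ are attracted to the origin. The converse is true for $d\le3$, and Bramson showed that it is false for $d\ge6$.

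We give a necessary and sufficient condition for exponential ergodicity that holds for all $d$ and all data. A recursion over the faces of the orthant, involving only $\theta$ and $R$, singles out a class of \emph{admissible} fluid paths. The SRBM is exponentially ergodic if and only if every admissible path is attracted to the origin. This is also equivalent to the existence of a stationary distribution with an exponential moment. In particular, neither property depends on $\Sigma$.

The admissible paths turn out to be exactly those that the SRBM follows with a probability decaying more slowly than exponentially. Unless some nonzero admissible path stays bounded for all positive and negative time, the same condition characterizes positive recurrence, and its failure forces escape at linear speed. Bramson's examples belong to the remaining class, and their stationary distributions have no exponential moments.
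\end{abstract}

\section{Introduction}

We study the stability of semimartingale reflecting Brownian motions (SRBMs), the diffusions that describe open queueing networks in heavy traffic. An SRBM lives on $S=\RR^d_+$ and has as its data a vector $\theta$, a positive definite matrix $\Sigma$ and a $d\times d$ matrix $R$. It satisfies
\begin{equation}\label{srbm}
Z(t)=Z(0)+B(t)+\theta t+RY(t)\in S,\qquad t\ge0,
\end{equation}
where $B$ is a driftless Brownian motion with covariance $\Sigma$ and $B(0)=0$, and
\begin{equation}\label{reg}
Y\text{ is continuous and nondecreasing},\quad Y(0)=0,\quad \int_0^\infty Z_k\,dY_k=0\ \text{ for all }k.
\end{equation}
All three processes are adapted to a filtration for which $B$ is a Brownian motion. Throughout, $R$ is \emph{completely-$S$}: each principal submatrix $R'$ admits $w\ge0$ with $R'w>0$. Taylor and Williams \cite{TW} proved that $(Y,Z)$ then exists from each initial state and is unique in law, and that $Z$ is Feller and strong Markov. We write $D=\{1,\dots,d\}$, $|x|=\sum_i|x_i|$ and $\tau_\rho=\inf\{t:|Z(t)|\le\rho\}$.

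One calls $Z$ \emph{positive recurrent} if, from every state, it reaches each neighborhood of the origin in finite mean time; it then has a stationary distribution. One calls $Z$ \emph{exponentially ergodic} if there are a stationary distribution $\pi$ and an $a>0$ with
\[
\|P_x(Z(t)\in\cdot)-\pi\|_{TV}\le C_xe^{-at}\qquad\text{for all }x\in S,\ t\ge0.
\]
The basic problem is to read such properties off the data. Positive recurrence was characterized for $M$-matrices by Harrison and Williams \cite{HW}, for $d=2$ by El Kharroubi et al.\ \cite{EK1}, and for $d=3$ by El Kharroubi et al.\ \cite{EK2} and Bramson et al.\ \cite{BDH}.

In general dimension, the main tool is the fluid model. A \emph{fluid path} is a solution $(y,z)$ of (\ref{srbm})--(\ref{reg}) with $B$ replaced by $0$. It is \emph{attracted to the origin} if $z(t)\to0$, and \emph{divergent} if $|z(t)|\to\infty$.

\begin{thm}[Dupuis--Williams, Budhiraja--Lee]\label{dw}
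If every fluid path is attracted to the origin, then $Z$ is positive recurrent \cite{DW} and exponentially ergodic \cite{BL}.
\end{thm}

For $d\le3$, this condition is also necessary \cite{BDH}. Bramson \cite{B} showed that it is not necessary for $d\ge6$, by constructing positive recurrent SRBMs with a divergent fluid path. Related sufficient conditions are given in \cite{ABD,Sa}. These results leave open whether any condition on $(\theta,R)$ is equivalent to a natural form of stability in all dimensions. We show that there is one for exponential ergodicity.

The fluid equations allow a path to rest on a face from which any noise would expel it. Our condition discards such paths. For $I\subseteq D$, the \emph{$I$-model} is the SRBM, or the fluid model, in $\RR^I_+$ with data $(\theta_I,\Sigma_{II},R_{II})$. Vectors indexed by a subset are padded with zeros when needed. Let $N(z)$ be the set of vanishing coordinates of $z$, and put
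\[
U_I=\{u\in\RR_+^I:\theta_I+R_{II}u=0\},\qquad U_\emptyset=\{0\}.
\]
Fluid paths are Lipschitz and satisfy $\dot y(t)\in U_{N(z(t))}$ for almost every $t$. We replace the sets $U_I$ by subsets $K_I$.

\begin{defn}\label{def}
Set $K_\emptyset=\{0\}$. Let $I\ne\emptyset$, and suppose that $K_J$ has been defined for all $J\subsetneq I$. An \emph{arc} of the $I$-model is a fluid path of that model on an interval $[0,T]$, $0<T<\infty$, such that $z$ is never $0$ and
\begin{equation}\label{adm}
\dot y(t)\in K_{N(z(t))}\qquad\text{for almost every }t.
\end{equation}
\begin{itemize}
\item $I$ is \emph{attracting} if $T\le C|z(0)|$ for some $C$ and all arcs. Then $K_I=U_I$.
\item $I$ is \emph{neutral} if $(|z(0)|+|z(T)|)/T\to0$ along some sequence of arcs. Then $K_I$ is the closed convex hull of the set $L_I$ of all limits of $y(T)/T$ along such sequences.
\item Otherwise, $I$ is \emph{repelling}, and $K_I=\emptyset$.
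\end{itemize}
We set $L_I=\emptyset$ when $I$ is not neutral. A fluid path, which may now visit the origin, is \emph{admissible} if it satisfies (\ref{adm}).
\end{defn}

The three cases are exclusive, $K_I\subseteq U_I$, and $\Sigma$ plays no role. When $R_{II}$ is nonsingular, $U_I$ has at most one point. So, when all principal minors of $R$ are nonzero, a fluid path is admissible exactly when $N(z(t))$ is repelling for only a null set of times.

For instance, a singleton $\{i\}$ is attracting, neutral or repelling according as $\theta_i$ is negative, zero or positive. For $\theta=(-1,-1)^T$ and $R=\left(\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right)$, arcs move away from the origin once they reach an axis. Hence $\{1,2\}$ is repelling, and the fluid path that rests at the origin is not admissible.

Our main result is the following.

\begin{thm}\label{main}
For every $d$ and all data $(\theta,\Sigma,R)$, the following are equivalent.
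\begin{enumerate}
\item[(a)] Every admissible fluid path is attracted to the origin.
\item[(b)] $D$ is attracting.
\item[(c)] $Z$ is exponentially ergodic.
\item[(d)] $Z$ has a stationary distribution $\pi$ with $\int e^{a|z|}\pi(dz)<\infty$ for some $a>0$.
\item[(e)] For some $a,\rho>0$, $E_x[e^{a\tau_\rho}]<\infty$ for all $x$.
\end{enumerate}
In particular, (c), (d) and (e) do not depend on $\Sigma$.
\end{thm}

The other two cases of Definition \ref{def} also have a probabilistic meaning.

\begin{thm}\label{tri}
(a) If $D$ is repelling, there is an $\eps>0$ such that, for every $x$, $P_x(|Z(t)|\le\eps t)\le e^{-\eps t}$ for all large $t$, and $\liminf_{t\to\infty}|Z(t)|/t\ge\eps$ almost surely.

(b) If $D$ is neutral, then $t^{-1}\log P_x(Z(t)\in O)\to0$ for every $x$ and every nonempty open $O\subseteq S$. Any stationary distribution satisfies $r^{-1}\log\pi(|z|>r)\to0$.

(c) $D$ is neutral if and only if there is an admissible path, defined for all $t\in\RR$, whose component $z$ is bounded and not identically $0$.
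\end{thm}

\begin{cor}\label{cor}
If $Z$ is positive recurrent, then $D$ is not repelling. If no path as in Theorem \ref{tri}(c) exists, then, for every $\Sigma$, $Z$ is positive recurrent if and only if every admissible fluid path is attracted to the origin.
\end{cor}

The last theorem shows that Definition \ref{def} discards precisely the right paths. We write
\[
X^r(t)=(Y^r(t),Z^r(t))=r^{-1}(Y(rt),Z(rt)),
\]
and $\|\cdot\|$ for the supremum norm on the time interval under consideration.

\begin{thm}\label{paths}
A fluid path $\xi=(y,z)$ on $[0,T]$ is admissible if and only if
\[
\lim_{r\to\infty}r^{-1}\log P_{rz(0)}(\|X^r-\xi\|<\delta)=0\qquad\text{for all }\delta>0.
\]
\end{thm}

These results locate the examples of \cite{B}. There, $y(t)=te_1$ and $z(t)=e_2+\dots+e_5+\delta_1te_6$, with $\delta_1>0$, is a divergent fluid path. It is admissible, because $N(z(t))=\{1\}$ for $t>0$ and $\theta_1=-1$. So $D$ is not attracting. Since the SRBM is positive recurrent, $D$ is neutral, and the stationary distribution has no exponential moment.

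When $K_J=U_J$ for all $J\subsetneq D$, every fluid path on $[0,T]$ that avoids the origin is an arc. Theorem \ref{main} then says that the Dupuis--Williams condition itself is necessary for exponential ergodicity. In general, the restriction to admissible paths cannot be dropped, as an example in Section 7 shows.

There are two things that we do not prove. We do not decide positive recurrence when $D$ is neutral; by \cite{B}, this can involve delicate Brownian estimates. Also, our condition is not a finite test. Gamarnik and Katz \cite{GK} showed that attraction of the fluid paths from a given initial state is undecidable, which suggests that no such test should be expected.

\subsection*{Sketch of the proof}

We use induction on $d$. Far from the origin, the SRBM coincides for a long time with that of a smaller model, and so it stays close to arcs. The difficulty is at the origin, where fluid scaling sees nothing: a trajectory that remains $o(t)$ up to time $t$ may pass through arbitrarily many intermediate scales.

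We treat all of these scales at once by means of a homogeneous Lipschitz function $V$. If $D$ is not neutral, $V$ can be chosen to increase at rate at least $1$ along arcs, and its sign decides between exponential ergodicity and transience. If $D$ is neutral, the SRBM can remain near the origin at subexponential cost by following arcs end to end. The noise enters mainly through two facts that hold for every $\Sigma$. It is negligible on the fluid scale, and it can move the process a distance $\eps t$ with probability $e^{-O(\eps t)}$.

Several ideas are borrowed. Recursion over faces goes back to the induced chains of Malyshev and Menshikov (see \cite{FMM}), where the velocity on a face is computed from a stationary distribution. Gluing local estimates on faces is the method of Dupuis and Ellis \cite{DE} and Ignatiouk-Robert \cite{I1} for large deviations. The work closest in spirit is \cite{I2}, which expresses the spectral radius and essential spectral radius of a Markov process through its sample path rate function, assuming a large deviation principle. We assume no such principle and compute no rate function. Instead, we identify the paths of zero cost from $(\theta,R)$ alone. The function $V$ is modeled on Conley's Lyapunov functions \cite{C} and Ma\~n\'e's action potential \cite{Ma}.

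Section 2 collects estimates on the SRBM. Section 3 is deterministic and constructs $V$. In Section 4, we state five propositions and deduce the above results from them. The upper bounds among these are proved in Section 5 and the lower bounds in Section 6. Section 7 contains the example.

\section{Basic estimates}

Whatever is proved for $D$ applies to each $I$-model. The letters $C$ and $c$ stand for positive constants that may change from line to line. We set $\one=(1,\dots,1)^T$ and $B^*(t)=\max_{s\le t}|B(s)|$.

We use the oscillation inequality for completely-$S$ matrices (\cite{BE}; see also \cite[Theorem 5.1]{W}). It states that if $f$ is continuous, $z=f+Ry\in S$, and $(y,z)$ satisfies (\ref{reg}), then on every interval
\begin{equation}\label{osc}
\Osc(y)+\Osc(z)\le C\Osc(f),
\end{equation}
with $C$ depending only on $R$. Consequently, if $f_n\to f$ uniformly, any corresponding solutions $(y_n,z_n)$ have a subsequence converging uniformly to a solution for $f$. We can also fix $\Lambda\ge2$ so that all fluid paths of all models satisfy $|\dot y|+|\dot z|\le\Lambda-1$, and
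\begin{equation}\label{growth}
\max_{s\le t}\big(|Y(s)|+|Z(s)-Z(0)|\big)\le\Lambda(t+B^*(t)).
\end{equation}
We often combine this with
\begin{equation}\label{gauss}
P(B^*(t)\ge v)\le Ce^{-cv^2/t}.
\end{equation}
The derivative of a Lipschitz function vanishes almost everywhere on its zero set. This gives the relation $\dot y\in U_{N(z)}$ mentioned above, and will be used without comment.

\begin{lem}\label{local}
Let $J\subseteq D$, and let $\sigma$ be the first time at which a coordinate of $Z$ outside $J$ vanishes. On an extension of the probability space, there is an SRBM of the $J$-model that agrees with $(Y_J,Z_J)$ on $[0,\sigma]$.
\end{lem}

\begin{proof}
Up to $\sigma$, the regulators outside $J$ vanish, so $(Y_J,Z_J)$ satisfies the equations of the $J$-model. After $\sigma$, continue with the law of that model started from $Z_J(\sigma)$. The resulting process satisfies the definition of an SRBM.
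\end{proof}

The next lemma allows us to steer the process, even from a corner.

\begin{lem}\label{steer}
(a) There is a $p>0$ such that, for all $x\in S$,
\[
P_x\Big(\max_{t\le1}\big(|Y(t)|+|Z(t)-x-t\one|\big)\le\tfrac14\Big)\ge p.
\]
(b) There is a $C$ such that, for all $t\ge1$ and all $2\Lambda$-Lipschitz $f:[0,t]\to S$,
\[
P_{f(0)}\Big(|Y(t)|\le1,\ \max_{s\le t}|Z(s)-f(s)|\le C\Big)\ge e^{-Ct}.
\]
(c) For compact $A\subset S$, compact $A'\subset(0,\infty)^d$ and $t\ge2$, there is a $c>0$ such that $P_x(Z(t)\in\cdot)\ge c\,\mathrm{Leb}(\cdot\cap A')$ for all $x\in A$.
\end{lem}

\begin{proof}
For (a), it suffices to show that the event occurs, whatever $x$ is, once $B(t)+\theta t$ is close enough to $t\one$ on $[0,1]$. Suppose that $(y_n,z_n)$ solves the reflection problem for $x_n+f_n$, with $f_n(0)=0$ and $f_n(t)\to t\one$ uniformly. By (\ref{osc}), along a subsequence, $y_n\to y$ uniformly and $x_n\to x\in[0,\infty]^d$. The coordinates with $x_i=\infty$ have $y_i=0$, and the others form a fluid path with drift $\one$.

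If $y\not\equiv0$, then at some time the set $J=\{i:\dot y_i>0\}$ is nonempty and $\one+R_{JJ}\dot y_J=0$. But the transpose of a completely-$S$ matrix is completely-$S$ \cite{RW}. So $w^TR_{JJ}>0$ for some $w\ge0$, and multiplying the equation by $w^T$ gives a contradiction. Hence $y_n\to0$, which proves (a).

For (b), apply (a) on $[0,1]$. Then require that $B(s)-B(1)+\theta(s-1)$ stay within $\frac14$ of $f(s-1)-f(0)$ on $[1,t]$. This has probability at least $e^{-Ct}$, by the Cameron--Martin formula and the small ball estimate for Brownian motion. On this event, $Z(s)$ stays within $\frac12$ of $f(s-1)+\one$ and does not touch the boundary.

Part (c) follows from (a), because Brownian motion killed at the boundary has a continuous positive transition density in the open orthant.
\end{proof}

\begin{lem}\label{occ}
(a) If $R$ is singular, then $Z$ has no stationary distribution.

(b) Suppose that $Z$ has no stationary distribution. Let $A$ be compact, $r,\eta>0$, and $\nu_n=\#\{0\le k<n:Z(kr)\in A\}$. Then $P_x(\nu_n\ge\eta n)\le Ce^{-cn}$ for all $x$ and $n$.
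\end{lem}

\begin{proof}
Part (a) is well known \cite{EK1,BDH}. If $w^TR=0$ and $w\ne0$, then $w\cdot Z$ is a nondegenerate Brownian motion with drift, which is not tight.

For (b), we first claim that $\sup_xE_x[\nu_m]/m\to0$. Otherwise, for suitable $x_m$, the measures $m^{-1}\sum_{k<m}P_{x_m}(Z(kr)\in\cdot)$ have a nonzero vague limit point $\varpi$. Let $Q_t$ be the transition kernel of $Z$. The Feller property gives $\varpi Q_r\le\varpi$, and equality holds because the total masses agree. Then $\int_0^r\varpi Q_s\,ds$ is a multiple of a stationary distribution, which is a contradiction.

Choose $m$ with $E_x[\nu_m]\le\eta m/4$ for all $x$. Since $e^v\le1+2v$ on $[0,1]$, we have $E_x[e^{\nu_m/m}]\le e^{\eta/2}$. By the Markov property, $E_x[e^{\nu_n/m}]\le e^{(n/m+1)\eta/2}$, and Markov's inequality completes the proof.
\end{proof}

\section{Admissible paths and Lyapunov functions}

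A \emph{curve} in the $I$-model is a pair $\xi=(y,z)$ of Lipschitz functions on $[0,T]$ with $y(0)=0$, $z(t)\in\RR^I_+$ and $|\dot y|+|\dot z|\le\Lambda$. It need not satisfy the fluid equations. A time $t$ is \emph{regular} if
\[
\dot y(t)\in K_{N(z(t))}\quad\text{and}\quad\dot z(t)=\theta_I+R_{II}\dot y(t).
\]
Let $\mu(\xi)$ be the measure of the set of times that are not regular. Let $\mu_0(\xi)$ be the measure of the set of times that are not regular or have $z(t)=0$. The admissible paths on $[0,T]$ are the curves with $\mu(\xi)=0$.

Curves can be restricted and concatenated, after shifting $y$ and time. They can also be \emph{scaled}, by replacing $\xi(t)$ with $\lambda\xi(t/\lambda)$. A function $V$ is \emph{homogeneous} if $V(\lambda x)=\lambda V(x)$ for $\lambda\ge0$.

\begin{prop}\label{closed}
If curves $\xi_n$ converge uniformly to $\xi$ and $\mu(\xi_n)\to0$, then $\xi$ is admissible.
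\end{prop}

\begin{prop}\label{lyap}
Let $\ell\in\RR^I$ and $\beta\in\RR$ satisfy $\ell\cdot u+\beta>0$ for all $u\in L_I$. Then there is a homogeneous Lipschitz function $V$ on $\RR^I_+$ such that, along every curve,
\begin{equation}\label{V}
\frac d{dt}V(z(t))+\ell\cdot\dot y(t)+\beta\ge0
\end{equation}
at almost every regular time with $z(t)\ne0$.
\end{prop}

When $I$ is not neutral, we may take $\ell=0$ and $\beta=-1$, so that $V$ increases along arcs. General $\ell$ are needed only for neutral sets with $R_{II}$ singular.

\begin{proof}[Proof of Propositions \ref{closed} and \ref{lyap}]
\emph{Step 1.} Let $\xi_n\to\xi$ be as in Proposition \ref{closed}, and let $J\subseteq I$. We show that if $J$ is empty, or Proposition \ref{lyap} holds for the $J$-model, then almost every $t$ with $N(z(t))=J$ is regular for $\xi$.

The fluid equations hold for $\xi_n$ up to errors $C\mu(\xi_n)$, so $\xi$ is a fluid path. Hence, at almost every such $t$, we have $\dot z_J(t)=0$ and $u:=\dot y(t)\in U_J$. There is nothing more to prove if $J$ is empty or attracting.

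Otherwise, suppose that $u\notin K_J$. Choose $\ell$ and $\beta$ with $\ell\cdot u+\beta<0$ and $\ell\cdot u'+\beta>0$ for all $u'\in K_J$, and take the corresponding $V$ on $\RR^J_+$. For small $h$ and large $n$, the coordinates of $z_n$ outside $J$ are positive on $[t,t+h]$. So the $J$-components of $\xi_n$ form a curve of the $J$-model there, and regular times remain regular. Inequality (\ref{V}) holds at almost every regular time of this curve, including those at the origin, where $\dot y_n\in K_J$. Its left side is always bounded. Integrating and letting $n\to\infty$ gives
\[
V(z_J(t+h))+\ell\cdot(y_J(t+h)-y_J(t))+\beta h\ge0.
\]
Since $z_J(t+h)=o(h)$, this contradicts $\ell\cdot u+\beta<0$.

It remains to prove Proposition \ref{lyap} for $I$, assuming it for all nonempty $J\subsetneq I$. Proposition \ref{closed} then follows from Step 1. Put
\[
\phi(\xi)=\ell\cdot y(T)+\beta T,\qquad F(\xi)=\phi(\xi)+A\mu_0(\xi),
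\]
where $A\ge|\beta|+\Lambda|\ell|$ will be chosen below. Both quantities are additive under concatenation and are multiplied by $\lambda$ under scaling.

\emph{Step 2.} By the hypothesis on $L_I$ and compactness, there is an $\eps>0$ such that
\begin{equation}\label{arcs}
\phi(\xi)\ge\eps T\quad\text{for every arc with }|z(0)|+|z(T)|\le3\eps T.
\end{equation}
We claim that, for large $A$, $F(\xi)\ge0$ for every curve satisfying
\begin{equation}\label{tent}
|z(0)|\le\eps T,\qquad|z(T)|\le\eps T,\qquad|z(t)|\ge\eps\min(t,T-t)\ \text{ on }[0,T].
\end{equation}
If not, there are such curves $\xi_n$ with $T=1$ and $\phi(\xi_n)+n\mu_0(\xi_n)<0$. Then $\mu(\xi_n)\to0$. A uniform limit point $\xi$ satisfies (\ref{tent}) and $\phi(\xi)\le0$. It avoids the origin on $(0,1)$, so by Step 1 its restriction to $[s,1-s]$ is an arc. Applying (\ref{arcs}) and letting $s\downarrow0$ gives $\phi(\xi)\ge\eps$, a contradiction.

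\emph{Step 3.} We show that $F(\xi)\ge0$ for every curve with $z(0)=z(T)=0$. Times at the origin contribute a nonnegative amount to $F$, so it suffices to treat one excursion from the origin. Fix a time in the excursion, and let $[s_0,s_1]$ be the component of $\{|z|\ge\eta\}$ containing it. As $\eta\downarrow0$, these intervals exhaust the excursion. We may therefore work on $[s_0,s_1]$, where $|z(s_0)|=|z(s_1)|=\eta\le\eps(s_1-s_0)$.

We cut this interval into pieces satisfying (\ref{tent}). Start with $\Pi=\{s_0,s_1\}$. As long as the compact set
\[
\{t\in[s_0,s_1]:|z(t)|\le\eps\dist(t,\Pi)\}
\]
is nonempty, add to $\Pi$ a point of this set at which $|z|$ is smallest. Each new point lies at distance at least $\eta/\eps$ from the earlier ones, so the procedure stops. The displayed set shrinks, so the values of $|z|$ at the points added are nondecreasing.

Let $a<b$ be neighbors in the final set $\Pi$. The one added later satisfies $|z|\le\eps(b-a)$, and hence so does the other. This also holds if $\Pi=\{s_0,s_1\}$. Because the procedure has stopped, $|z(t)|>\eps\min(t-a,b-t)$ on $[a,b]$. Thus each piece satisfies (\ref{tent}), and Step 2 gives the claim.

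\emph{Step 4.} Define
\[
V(x)=\inf\{F(\xi):\xi\text{ is a curve with }z(0)=x,\ z(T)=0\},
\]
allowing $T=0$. The segment from $x$ to $x'$, traversed at unit speed with $y=0$, has $F\le2A|x-x'|$. By Step 3, $V(0)=0$ and $|V(x)|\le2A|x|$. Concatenation shows that $V$ is Lipschitz, and scaling shows that it is homogeneous. For any curve and $s<t$,
\[
V(z(s))\le F(\xi|_{[s,t]})+V(z(t)).
\]
Lebesgue's differentiation theorem now yields (\ref{V}).
\end{proof}

The next result describes attracting and neutral sets in terms of whole paths. The compactness argument in part (a) is familiar from Stolyar \cite{St}.

\begin{prop}\label{geom}
(a) $D$ is attracting if and only if every admissible path is attracted to the origin. In this case, every admissible path has $z(t)=0$ for $t\ge C|z(0)|$.

(b) Theorem \ref{tri}(c) holds.
\end{prop}

\begin{proof}
(a) If $D$ is attracting, an admissible path reaches the origin by time $C|z(0)|$. It cannot leave again, since that would produce arcs of duration bounded below with arbitrarily small initial points.

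Conversely, suppose that all admissible paths are attracted to the origin. There is a $T_0$ such that each arc with $|z(0)|=1$ and duration at least $T_0$ reaches $\{|z|=\frac12\}$ by time $T_0$. Otherwise, Proposition \ref{closed} would give an admissible path on $[0,\infty)$ with $|z|\ge\frac12$. By scaling and iteration, an arc of duration at least $2T_0|z(0)|$ would reach the origin, which is impossible.

(b) Given a path as in Theorem \ref{tri}(c), consider a maximal interval on which $z\ne0$. Whether this interval is bounded or not, its compact subintervals supply arcs showing that $D$ is neutral.

Conversely, take arcs on $[0,1]$ with $|z_n(0)|+|z_n(1)|\to0$ that converge uniformly. The limit is admissible and begins and ends at the origin. If its component $z$ is not identically $0$, repeat it periodically. Otherwise, $m_n=\max|z_n|\to0$. Let $t_n$ maximize $|z_n(t)|-\sqrt{m_n}\,|t-\frac12|$, and set $\rho_n=|z_n(t_n)|>0$. Then
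\[
|t_n-\tfrac12|\le\sqrt{m_n},\qquad|z_n(t)|\le\rho_n+\sqrt{m_n}\,|t-t_n|.
\]
Shift $t_n$ to time $0$ and scale by $1/\rho_n$. A limit point is an admissible path on $\RR$ with $|z(t)|\le|z(0)|=1$.
\end{proof}

\section{Main steps of the proof of Theorem \ref{main}}

We state five propositions here and prove them in Sections 5 and 6. The first shows that the sign of $V$ decides stability.

\begin{prop}\label{sign}
Let $V$ be a homogeneous Lipschitz function on $S$ such that $V(z(T))-V(z(0))\ge T$ for every arc.

(a) If $V\le0$, then $D$ is attracting, $Z$ is positive recurrent, and (c), (d) and (e) of Theorem \ref{main} hold.

(b) If $V$ takes a positive value, then $D$ is repelling and $Z$ has no stationary distribution.
\end{prop}

By Proposition \ref{lyap}, such a $V$ exists whenever $D$ is not neutral. So the conclusions of (a) hold whenever $D$ is attracting, and those of (b) whenever $D$ is repelling.

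The next two propositions show that behavior which is not admissible is exponentially unlikely, first at the origin and then along a whole path.

\begin{prop}\label{origin}
(a) If $D$ is repelling, there is an $\eps>0$ such that, for all large $t$,
\[
\sup_{|x|\le\eps t}P_x(|Z(t)|\le\eps t)\le e^{-\eps t}.
\]
(b) For each $u\in U_D\setminus K_D$, there is an $\eps>0$ such that, for all large $t$,
\[
\sup_{|x|\le\eps t}P_x(|Z(t)|\le\eps t,\ |Y(t)-ut|\le\eps t)\le e^{-\eps t}.
\]
\end{prop}

\begin{prop}\label{upper}
Let $\mathcal A_T$ be the set of admissible paths on $[0,T]$. For all $T,m,\delta>0$, there is a $c>0$ such that, for all large $r$,
\[
\sup_{|x|\le mr}P_x(\dist(X^r,\mathcal A_T)\ge\delta)\le e^{-cr}.
\]
\end{prop}

For the lower bounds, we need two definitions. Let $\xi=(y,z)$ be a Lipschitz pair on $[0,T]$ with $y(0)=0$ and $z(t)\in S$. We say that $\xi$ has \emph{cost at most $a$} if, for each $\delta>0$, there is a $\delta'>0$ such that
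\begin{equation}\label{cost}
P_x(\|Z^r-z\|\le\delta,\ \|Y^r-y\|\le a+\delta)\ge e^{-(a+\delta)r}
\end{equation}
for all large $r$ and all $x\in S$ with $|x/r-z(0)|\le\delta'$. For a curve $\xi$, we define $\mathcal E(\xi)=\int_0^Tq(t)\,dt$, where
\[
q(t)=\begin{cases}\min\big(1,\,|\dot z(t)-\theta-R\dot y(t)|^2\big)&\text{if }\dot y(t)\in K_{N(z(t))},\\1&\text{otherwise.}\end{cases}
\]

\begin{prop}\label{lower}
There is a $C_0$ such that every curve $\xi$ has cost at most $C_0\mathcal E(\xi)$. In particular, admissible paths have cost $0$.
\end{prop}

The square in the definition of $q$ is used in part (b) of the final proposition.

\begin{prop}\label{heavy}
Suppose that $D$ is not attracting.

(a) For each $\rho$ and all $x$ with $|x|$ large enough, $t^{-1}\log P_x(\tau_\rho>t)\to0$.

(b) Any stationary distribution $\pi$ satisfies $r^{-1}\log\pi(|z|>r)\to0$.
\end{prop}

\subsection*{Demonstration of Theorem \ref{main}}

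Conditions (a) and (b) are equivalent by Proposition \ref{geom}. Condition (b) implies (c), (d) and (e) by Proposition \ref{sign}. Each of (d) and (e) implies (b) by Proposition \ref{heavy}. Finally, suppose that (c) holds. With $t=r/(2\Lambda)$, (\ref{growth}) and (\ref{gauss}) give
\[
\pi(|z|>r)\le P_0(|Z(t)|>r)+Ce^{-at}\le Ce^{-cr}.
\]
So (c) implies (d). \qed

\subsection*{Demonstration of Theorems \ref{tri} and \ref{paths}, and Corollary \ref{cor}}

Theorem \ref{tri}(a) follows from Proposition \ref{origin}(a). For the almost sure statement, apply the Borel--Cantelli lemma at integer times and use (\ref{growth}) in between. Part (c) is Proposition \ref{geom}(b), and the second statement of part (b) is Proposition \ref{heavy}(b).

For the first statement of (b), take $u\in K_D$. The path $(ut,0)$ is admissible and so has cost $0$. Hence, for $\eta\in(0,1)$ and large $t$,
\[
P_x\big(|Z((1-\eta)t)|\le\eta t/2\big)\ge e^{-\eta t}.
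\]
By Lemma \ref{steer}(b), the process then lies in a fixed compact set at time $t-2$ with conditional probability at least $e^{-C\eta t}$. By Lemma \ref{steer}(c), it is in $O$ at time $t$ with conditional probability bounded below. Now let $\eta\downarrow0$.

Theorem \ref{paths} follows from Proposition \ref{lower} when $\xi$ is admissible. Otherwise, $\dist(\xi,\mathcal A_T)>0$ by Proposition \ref{closed}, and Proposition \ref{upper} applies.

A positive recurrent SRBM returns to $\{|z|\le1\}$ at arbitrarily large times, so Theorem \ref{tri}(a) shows that $D$ is not repelling. If $D$ is not neutral either, it is attracting. Together with Propositions \ref{geom} and \ref{sign}, this proves Corollary \ref{cor}. \qed

\section{Demonstration of Propositions \ref{sign}, \ref{origin} and \ref{upper}}

We prove the three propositions together, by induction on the dimension. Assume that they hold for all $J$-models with $J\subsetneq D$; for $J=\emptyset$, there is nothing to assume. Set $M=d(2\Lambda+2)$. The first lemma shows that the process follows arcs when it is far from the origin.

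\begin{lem}\label{far}
(a) For each $\delta>0$, the $P_x$-probability that $X^r$ is within $\delta$ of an arc on $[0,1]$ tends to $1$ as $r\to\infty$, uniformly over $|x|\ge Mr$.

(b) From each $x\ne0$, there is an arc of duration $|x|/M$.
\end{lem}

\begin{proof}
Let $J=\{j:x_j<(2\Lambda+2)r\}$. Then $J\ne D$ and $|x_J|\le Mr$. Fix a small $\delta_1\le1$. On $\{B^*(r)\le\delta_1r\}$, the coordinates of $Z^r$ outside $J$ are at least $2$ on $[0,1]$, by (\ref{growth}). Apply Lemma \ref{local}, and Proposition \ref{upper} for the $J$-model. With probability tending to $1$ uniformly, $(Y_J^r,Z_J^r)$ is within $\delta_1$ of an admissible path $(y_J,z_J)$ of that model.

For $i\notin J$, set $y_i=0$ and
\[
z_i(t)=x_i/r+\theta_it+\sum_{j\in J}R_{ij}y_j(t).
\]
These functions are within $C\delta_1$ of $Z_i^r$, and are therefore positive. So $(y,z)$ is an arc within $C\delta_1$ of $X^r$. This proves (a).

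For (b), we may assume that $|x|=M$. Applying (a) with initial states $rx$ gives arcs on $[0,1]$ whose initial points tend to $x$. A limit point is admissible, and it avoids the origin because $M>\Lambda$.
\end{proof}

The second lemma turns a Lyapunov function for arcs into one for the SRBM.

\begin{lem}\label{step}
Let $V$ be homogeneous and Lipschitz, and suppose that
\[
V(z(T))-V(z(0))+\ell\cdot y(T)+\beta T\ge0
\]
for every arc. For each $\gamma>0$, there are $r\ge2$ and $\alpha,\kappa>0$ such that
\[
\Delta=V(Z(r))-V(Z(0))+\ell\cdot Y(r)+(\beta+\gamma)r
\]
satisfies $E_x[e^{-\alpha\Delta}]\le1$ for $|x|\ge Mr$, and $E_x[e^{-\alpha\Delta}]\le e^\kappa$ for all $x$.
\end{lem}

\begin{proof}
By (\ref{growth}), $|\Delta|\le C(r+B^*(r))$. By Lemma \ref{far}(a) and homogeneity, $\Delta\ge\gamma r/2$ with probability tending to $1$ as $r\to\infty$, uniformly over $|x|\ge Mr$. The second moments of $\Delta/r$ are bounded. So we can fix $r$ with $E_x[\Delta]\ge\gamma r/4$ for all such $x$. The first bound now follows, for small $\alpha$, from $e^{-v}\le1-v+v^2e^{|v|}$. The second follows from the bound on $|\Delta|$.
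\end{proof}

\begin{proof}[Proof of Proposition \ref{sign}]
Every arc satisfies $T\le C(|z(0)|+|z(T)|)$, so $D$ is not neutral. Apply Lemma \ref{step} with $\ell=0$, $\beta=-1$ and $\gamma=\frac12$. Put $W=e^{-\alpha V}$ and $A=\{|z|\le Mr\}$. Then
\begin{equation}\label{drift}
E_x[W(Z(r))]\le e^{-\alpha r/2}W(x)+C1_A(x).
\end{equation}
In particular, $e^{\alpha kr/2}W(Z(kr))$ is a supermartingale until the chain $Z(kr)$ enters $A$.

(a) If $V\le0$, every arc satisfies $T\le-V(z(0))\le C|z(0)|$, so $D$ is attracting. Lemma \ref{far}(b) gives $V(x)\le-|x|/M$, that is, $W(x)\ge e^{\alpha|x|/M}$. The supermartingale yields
\[
E_x[e^{\alpha\tau_{Mr}/2}]\le W(x),
\]
which is (e).

By Lemma \ref{steer}(c), the chain $Z(kr)$ is irreducible and aperiodic, and compact sets are small. We can therefore apply the geometric ergodic theorem to (\ref{drift}) \cite[Theorem 15.0.1]{MT}. The chain has a unique invariant law $\pi$, with $\int W\,d\pi<\infty$, and converges to it geometrically in total variation from each state. It also reaches each set of positive $\pi$-measure in finite mean time, and all nonempty open sets have positive $\pi$-measure. By uniqueness, $\pi$ is stationary for $Z$. The total variation distance to $\pi$ is nonincreasing in $t$. This gives (c), (d) and positive recurrence.

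(b) Suppose that $V(x_0)>0$. Along arcs from $x_0$, $V$ increases, and so $|z|$ is bounded below. Concatenating the arcs of Lemma \ref{far}(b) gives arbitrarily long arcs from $x_0$. Thus $D$ is not attracting, and hence is repelling.

The open set $\{V>\max_AV\}$ is nonempty. From a point $x$ in it, the chain enters $A$ with probability at most $\exp(-\alpha(V(x)-\max_AV))<1$. If it does not enter $A$, the supermartingale is almost surely bounded, and so $V(Z(kr))\to\infty$. By Lemma \ref{steer}(c), it follows that $P_x(|Z(kr)|\to\infty)>0$ for every $x$. This rules out a stationary distribution.
\end{proof}

The following proof is where the intermediate scales are controlled. The function $V$ handles all times spent outside a fixed compact set, and Lemma \ref{occ} handles the rest.

\begin{proof}[Proof of Proposition \ref{origin}]
In both parts, $Z$ has no stationary distribution. If $D$ is repelling, this follows from Proposition \ref{sign}. Otherwise, we are in part (b), and $D$ is neutral. Then $U_D$ contains both $u$ and a point of $K_D$, so $R$ is singular and Lemma \ref{occ}(a) applies.

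If $D$ is repelling, take $\ell=0$, $\beta=-1$ and $\gamma=\frac14$. If $D$ is neutral, choose $\ell$, $\beta$ and $\gamma>0$ so that $\ell\cdot u+\beta=-4\gamma$ and $\ell\cdot u'+\beta>0$ for all $u'\in K_D$. Take $V$ from Proposition \ref{lyap}, and $r,\alpha,\kappa$ from Lemma \ref{step}. Let
\[
H_n=V(Z(nr))-V(Z(0))+\ell\cdot Y(nr)+(\beta+\gamma)nr,
\]
and let $\nu_n$ be as in Lemma \ref{occ}, with $A=\{|z|\le Mr\}$. By Lemma \ref{step} and the Markov property, $E_x[\exp(-\alpha H_n-\kappa\nu_n)]\le1$. Hence
\begin{equation}\label{H}
P_x(H_n\le-2\gamma nr)\le e^{-\alpha\gamma nr}+P_x(\kappa\nu_n\ge\alpha\gamma nr)\le Ce^{-cn}
\end{equation}
for all $x$ and $n$.

Let $n=\lfloor t/r\rfloor$. By (\ref{growth}) and (\ref{gauss}), $(Y,Z)$ moves by at most $\eps t$ on $[nr,t]$, outside an event whose probability is superexponentially small in $t$. Apart from this exception, the event in the proposition implies
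\[
H_n\le-3\gamma nr+C\eps t
\]
for $|x|\le\eps t$ and large $t$, with $C$ independent of $\eps$. When $\ell=0$, no condition on $Y$ is needed for this. For small $\eps$, the right side is at most $-2\gamma nr$. The constants in (\ref{H}) do not depend on $\eps$, so both parts follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $\mathcal F$ be the compact set of fluid paths on $[0,T]$ with $|z(0)|\le m$. We first show that each $\xi\in\mathcal F\setminus\mathcal A_T$ has an open neighborhood in which $X^r$ lies with exponentially small probability, uniformly in the initial state.

Choose a time $t<T$ at which $\xi$ is differentiable and, with $J=N(z(t))$,
\[
\dot z_J(t)=0,\qquad u:=\dot y(t)\in U_J\setminus K_J.
\]
Take $\eps$ from Proposition \ref{origin}(b) for the $J$-model. Choose $h>0$ so small that the coordinates of $z$ outside $J$ are positive on $[t,t+h]$ and
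\[
|z_J(t+h)|+|y(t+h)-y(t)-uh|\le\eps h/2.
\]
Suppose that $X^r$ is sufficiently close to $\xi$. Then $|Z_J(rt)|\le\eps rh$, and the process restarted at time $rt$ agrees for a time $rh$ with an SRBM of the $J$-model, by Lemma \ref{local}. That SRBM realizes the event in Proposition \ref{origin}(b) at time $rh$. This has probability at most $e^{-\eps rh}$.

Finitely many such neighborhoods cover $\{\xi\in\mathcal F:\dist(\xi,\mathcal A_T)\ge\delta\}$. Together with $\{\dist(\cdot,\mathcal A_T)<\delta\}$, they form an open set containing $\mathcal F$. By the compactness statement following (\ref{osc}), there is an $\eta>0$ such that $X^r$ lies in this open set whenever $|x|\le mr$ and $B^*(rT)\le\eta r$. The proposition now follows from (\ref{gauss}). This completes the induction.
\end{proof}

\section{Demonstration of Propositions \ref{lower} and \ref{heavy}}

We use three properties of the cost defined in (\ref{cost}).
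\begin{enumerate}
\item[(i)] Bounds on the cost add under concatenation, and are multiplied by $\lambda$ under scaling by $\lambda$.
\item[(ii)] If $\xi_n\to\xi$ uniformly, with a common initial point, and $\xi_n$ has cost at most $a_n\to a$, then $\xi$ has cost at most $a$.
\item[(iii)] If $|\dot y|+|\dot z|\le2\Lambda$ on $[0,T]$, then $\xi$ has cost at most $C_1T$, for a constant $C_1$.
\end{enumerate}
The first two follow from the definition and the Markov property. For the third, apply Lemma \ref{steer}(b) to the coordinatewise positive part of $rz(s/r)+x-rz(0)$.

Call $J$ \emph{free} if, for each $u\in K_J$, the path $(ut,0)$, $0\le t\le1$, has cost $0$ in the $J$-model. The empty set is free. Proposition \ref{lower} is the combination of the next two lemmas.

\begin{lem}\label{glue}
There is a $C_0$ such that a curve $\xi$ has cost at most $C_0\mathcal E(\xi)$ whenever all of the sets $N(z(t))$ are free.
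\end{lem}

\begin{proof}
We first treat a linear piece $(ut,z_0+vt)$, $0\le t\le h$, whose set of vanishing coordinates is a fixed free set $J$, and for which $u\in K_J$. Put $b=v-\theta-Ru$, and note that $b_J=0$. We claim that this piece has cost at most $C|b|^2h$.

Let $P'$ refer to the SRBM with drift $\theta+b$. Its $J$-model is the same as before. Fix a small $\delta_1$. By (\ref{gauss}), $P'(B^*(rh)>\delta_1r)\le e^{-c_1r}$ for some $c_1>0$ and all large $r$. Take $\delta_2<\min(\delta_1,c_1)$. Since $J$ is free, there is a $\delta'\le\delta_1$ with the following property. When $|x/r-z_0|\le\delta'$, the scaled $J$-model process of Lemma \ref{local} stays within $2\delta_2$ of $(ut,0)$ with probability at least $e^{-\delta_2r}$.

If also $B^*(rh)\le\delta_1r$, then (\ref{srbm}) keeps the other coordinates of $Z^r$ within $C\delta_1$ of those of $z_0+vt$, up to the first time one of them vanishes. For small $\delta_1$, none of them can then vanish. So the event $G$ that $X^r$ is within $C\delta_1$ of the linear piece has $P'_x(G)\ge\frac12e^{-\delta_2r}$ for large $r$. By Girsanov's theorem, uniqueness in law and the Cauchy--Schwarz inequality,
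\[
P_x(G)\ge P'_x(G)^2\exp(-rh\,b^T\Sigma^{-1}b).
\]
This proves the claim.

Now let $\xi$ be a curve as in the lemma. Let $\Gamma$ be the set of Lebesgue points $t\in(0,T)$ of $q$ at which $q(t)<1$, $\xi$ is differentiable, and $\dot z_i(t)=0$ for all $i\in N(z(t))$. Its complement has measure at most $\mathcal E(\xi)$. Fix $\eta\in(0,1)$. For $t\in\Gamma$ and all sufficiently small $h\le\eta$, the coordinates of $z(t)+s\dot z(t)$ outside $N(z(t))$ are positive for $0\le s\le h$, and
\[
|\xi(t+h)-\xi(t)-h\dot\xi(t)|\le\eta h,\qquad q(t)h\le\int_t^{t+h}q+\eta h.
\]
By Vitali's covering theorem, finitely many disjoint intervals $[t,t+h]$ of this kind cover $\Gamma$ up to measure $\eta$.

On each of them, replace $\xi$ by its tangent line at $t$ for a time $(1-\eta)h$, followed by the straight segment to $\xi(t+h)$. The latter has speed at most $\Lambda+1$. Apply the claim to the tangent pieces, and (iii) to everything else. By (i), the modified pair has cost at most
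\[
C\mathcal E(\xi)+C\eta(T+1).
\]
It has the same initial point as $\xi$ and converges uniformly to $\xi$ as $\eta\downarrow0$. The lemma follows from (ii).
\end{proof}

\begin{lem}
Every set $J\subseteq D$ is free.
\end{lem}

\begin{proof}
By induction, it suffices to show that $D$ is free when all of its proper subsets are. There is nothing to prove if $D$ is repelling.

Suppose that $D$ is attracting, and let $u\in K_D$. By Proposition \ref{sign} and Lemma \ref{occ}(a), $R$ is nonsingular. By Proposition \ref{geom}(a), an admissible path with $|z(0)|\le2\delta'$ satisfies $|z(t)|\le C\delta'$ for all $t$. It therefore also satisfies
\[
|y(t)-ut|=|R^{-1}(z(t)-z(0))|\le C\delta'.
\]
By Proposition \ref{upper}, when $|x|\le\delta'r$, $X^r$ is within $\delta'$ of such a path with probability tending to $1$ uniformly. So $(ut,0)$ has cost $0$.

Suppose that $D$ is neutral. Arcs have cost $0$, by Lemma \ref{glue} and the induction hypothesis. Given $u\in L_D$ and $\eta\in(0,1)$, take an arc on $[0,1]$ with
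\[
|z(0)|+|z(1)|+|y(1)-u|\le\eta.
\]
Join both of its ends to the origin by unit speed segments. The resulting loop has duration in $[1,1+\eta]$ and cost at most $C_1\eta$. Scale it to have duration $1/n$ and repeat it $n$ times. This gives a curve on $[0,1]$ that starts at the origin, has cost at most $C_1\eta$, and lies within $C(\eta+1/n)$ of $(ut,0)$. By (ii), $(ut,0)$ has cost $0$.

By rapidly alternating such paths and using (i) and (ii), we obtain the same conclusion for convex combinations of points of $L_D$, and then for their limits.
\end{proof}

For part (b) of the remaining proposition, an arc that merely lingers is not enough, since we must reach a distant point. We obtain one by slowly dilating the arc. Dilation preserves the faces of the orthant, and so its cost is quadratic in the rate of dilation.

\begin{proof}[Proof of Proposition \ref{heavy}]
Since $D$ is not attracting, there are arcs of any given duration with $|z(0)|$ arbitrarily small. Fix $\eta\in(0,\frac12)$.

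(a) Take an arc on $[0,1]$ with $|z(0)|\le\eta$. On the segment from $x$ to $tz(0)$, the norm is at least $\min(|x|,t|z(0)|)$. Suppose that $|x|>\rho+C$, with $C$ as in Lemma \ref{steer}(b), and that $t$ is large. By that lemma, the process comes within $C$ of $tz(0)$ before time $\tau_\rho$ with probability at least $e^{-C'\eta t}$, where $C'$ does not depend on $\eta$. Now apply (\ref{cost}) to the arc, with $a=0$, $r=t$ and $\delta<\min(\eta,\frac12\min|z|)$. The process avoids $\{|z|\le\rho\}$ for a further time $t$ with probability at least $e^{-\eta t}$. Since $\eta$ is arbitrary, (a) follows.

(b) Take an arc on $[0,3]$ with $|z(0)|\le\eta^2$. Define
\[
\lambda(t)=\exp\Big(\eta\int_0^t\frac{dv}{|z(v)|}\Big),\qquad s(t)=\int_0^t\lambda(v)\,dv,
\]
and
\[
\hat z(s(t))=\lambda(t)z(t),\qquad\hat y(s(t))=\int_0^t\lambda(v)\dot y(v)\,dv.
\]
At corresponding times, $\hat z$ and $z$ have the same vanishing coordinates, and
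\[
\frac{d\hat y}{ds}=\dot y,\qquad\frac{d\hat z}{ds}=\dot z+\eta\frac z{|z|}.
\]
So $(\hat y,\hat z)$ is a curve on $[0,s(3)]$ with $q=\eta^2$.

We claim that $|\hat z(s_1)|>\eta s_1/2$ for some $s_1\in[1,s(3)]$. Otherwise, regarding $\lambda$ as a function of $s$, we would have $d(\log\lambda)/ds=\eta/|\hat z|\ge2/s$ on that interval. Hence $\lambda\ge s^2$ there. Since $\lambda\ge1$ everywhere, this would give
\[
3=\int_0^{s(3)}\frac{ds}\lambda\le1+\int_1^\infty\frac{ds}{s^2}=2,
\]
which is absurd.

Stop the curve at $s_1$, and precede it by the unit speed segment from the origin to $z(0)$. The result has
\[
\mathcal E\le\eta^2+\eta^2s_1\le4\eta|\hat z(s_1)|.
\]
After scaling, we have a curve on some $[0,T]$ that runs from the origin to a point of norm $2$ and has $\mathcal E\le8\eta$. Let $A$ be a bounded set with $\pi(A)>0$. By stationarity and Proposition \ref{lower}, for large $r$,
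\[
\pi(|z|>r)\ge\pi(A)\inf_{x\in A}P_x(|Z(rT)|>r)\ge\pi(A)e^{-(8C_0+1)\eta r}.
\]
Letting $\eta\downarrow0$ proves (b).
\end{proof}

\section{An example}

We close by checking that the word ``admissible'' cannot be omitted from Theorem \ref{main}. The computation also shows how the criterion is applied. Let
\[
\theta=\begin{pmatrix}-25\\-7\\-61\\-2\\13\\14\end{pmatrix},\qquad
R=\begin{pmatrix}
1&3&0&12&0&0\\
0&1&3&3&0&0\\
3&0&1&30&0&0\\
0&0&0&1&1&0\\
-16&-16&-16&0&1&1\\
-16&-16&-16&0&0&1
\end{pmatrix}.
\]
The upper left $3\times3$ block is the spiraling matrix of Bernard and El Kharroubi \cite{BE}. The restrictions of $w=(.01,.01,.01,1,1,1)^T$ show that $R$ is completely-$S$. There is a divergent fluid path, given by
\[
y(t)=(\tfrac14,\tfrac14,\tfrac14,2,0,0)^Tt,\qquad z(t)=(0,0,0,0,1,2)^Tt.
\]
We show that all admissible paths are nonetheless attracted to the origin. By Theorem \ref{main}, $Z$ is then exponentially ergodic for every $\Sigma$.

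Put $I_1=\{1,2,3,4\}$ and $I_2=I_1\cup\{5\}$. Consider a fluid path of the $I_1$-, $I_2$- or $D$-model; relations between derivatives are understood almost everywhere. With indices taken modulo $3$,
\[
\dot z_i=-a_i+\dot y_i+3\dot y_{i+1}\quad(i=1,2,3),\qquad a=(1,1,1)+(2-\dot y_4)(12,3,30).
\]
The fourth equation gives $\dot y_4\le2$, so $a_i\ge1$. Set $m=\min(z_1,z_2,z_3)$ and $g=\dot y_1+\dot y_2+\dot y_3$. Then
\begin{equation}\label{ex}
\dot m\le-1\ \text{ if }m>0,\qquad g\ge1\ \text{ if }m=0\text{ and }N(z)\not\supseteq I_1.
\end{equation}
For the second statement, note that $z_i=0<z_{i+1}$ gives $\dot y_i=a_i\ge1$, whereas $z_1=z_2=z_3=0<z_4$ gives $4g=93$.

On arcs of the $I_1$-model, $V=z_1+z_2+z_3-4m-47z_4$ satisfies $\dot V\ge1$. Indeed, $\dot V=-3+4g-4\dot m$ when $z_4=0$, and $\dot V\ge-93+94$ when $z_4>0$. Since $V(e_1)>0$, Proposition \ref{sign}(b) shows that $I_1$ is repelling.

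Arcs of the $I_2$-model therefore spend no time with $N(z)\supseteq I_1$. On them, $V=z_4-z_5-16m$ satisfies
\[
\dot V=-15+\dot y_4+16g-16\dot m\ge1,
\]
by (\ref{ex}). Since $V(e_4)>0$, $I_2$ is repelling as well.

Now take an admissible path of the full model. By (\ref{ex}), $m=0$ from some time on. After that, $\dot z_6=14-16g\le-2$ whenever $z_6>0$, because $I_1$ and $I_2$ are repelling. So eventually $z_6\equiv0$. Then $\dot z_5=-1+\dot y_5$, so eventually $z_5\equiv0$ and $\dot y_5=1$. In the same way, eventually $z_4\equiv0$ and $\dot y_4=1$, so that $a=(13,4,31)$.

At this stage $\dot y_2\le4$, and hence $\dot z_1\le-1$ whenever $z_1>0$. Once $z_1\equiv0$, we have
\[
\dot z_2=-4+\dot y_2+3\dot y_3,\qquad\dot z_3=8-9\dot y_2+\dot y_3.
\]
No time is spent with $z_3=0<z_2$, since there $\dot z_3\ge8$. When $z_3>0$, we have $3\dot z_2+\dot z_3=-4-6\dot y_2\le-4$. The path therefore reaches the origin and stays there.

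\end{document}
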